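\documentclass[11pt,leqno]{amsart}

\usepackage[a4paper, margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{Theorem*}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{Corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\kk}{\Bbbk}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\im}{\mathrm{im}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\IG}{\mathrm{IG}}
\newcommand{\Sp}{\mathrm{Sp}}
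\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}

\title[The tilting module conjecture]{On the tilting module conjecture\\above the Coxeter number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Donkin's tilting module conjecture fails for the group $\Spin_p$ in characteristic $p$, for $p=29$ and for all sufficiently large primes $p$. The Coxeter number of this group is $h=p-1$. This answers a question of Riche and Williamson, who asked whether the conjecture holds for $p>h$, and it disproves a conjecture of Bendel, Nakano, Pillen and Sobaje.
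\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a simply connected simple algebraic group over an algebraically closed field $\kk$ of characteristic $p>0$, with Coxeter number $h$ and first Frobenius kernel $G_1$. We write $X_1$ for the set of restricted weights and $T(\lambda)$ for the indecomposable tilting module of highest weight $\lambda$. For $\lambda\in(p-1)\rho+X_1$, the module $T(\lambda)$ is projective over $G_1$, and the \emph{tilting module conjecture} of S.~Donkin \cite{Donkin} predicts that it is indecomposable over $G_1$. The conjecture would identify the characters of the projective indecomposable $G_1$-modules, which determine the simple characters of $G$, with tilting characters.

The conjecture holds for $p\geq 2h-2$ by work of J.C.~Jantzen \cite{Jantzen80}. C.~Bendel, D.~Nakano, C.~Pillen and P.~Sobaje lowered this bound to $2h-4$ in \cite{BNPS3}. They also found the first counterexamples \cite{BNPS0,BNPS2}, all of which have $p\leq 3$ and $p<h$. S.~Riche and G.~Williamson asked whether $p>h$ is sufficient, because their character formula for simple modules would then extend to this range \cite[Remark 1.6]{RW}. More recently, it was conjectured in \cite[Section 4.4]{BNPS4} that $p\geq h$ is sufficient. We prove that neither bound suffices; see Theorem \ref{thm:main}.

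\begin{Theorem*}
Let $p=2n+1$ be a prime and suppose that there are integers $2\leq i\leq l<m$ with
\[ n=m+l-i+3 \qquad\text{and}\qquad im\equiv(i-1)(l+1) \pmod p . \]
Then the tilting module conjecture fails for $G=\Spin_{2n+1}$ in characteristic $p=h+1$, for a weight that is regular with respect to the dot action.
\end{Theorem*}

\begin{Corollary*}
The tilting module conjecture fails for $\Spin_p$ in characteristic $p$ when $p=29$, when $p\geq 37$ and $p\equiv 7 \pmod{10}$, and when $p$ is sufficiently large.
\end{Corollary*}

Let us describe the proof. The direct image of a parity complex from the affine flag variety to the affine Grassmannian is a sum of shifted tilting modules, under the geometric Satake equivalence, and Chern classes act on it by homomorphisms of $G$-modules. We show that the tilting module conjecture forces certain of these homomorphisms to have a direct summand as their image. Now let $V$ and $S$ be the natural module and the spin module of $\Spin_{2n+1}$. For $p=2n+1$, the tilting module $V\otimes S$ has a submodule $S$ which is not a direct summand. We construct a homomorphism of the above kind whose image contains this submodule and is a sum of copies of $S$. The congruence in the theorem says that the homomorphism annihilates the highest weight space of $V\otimes S$.

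The passage from $G$-modules to geometry rests on the tilting character formula of \cite{AMRW} and on the comparison of spherical and antispherical $p$-canonical bases in \cite{RW}. A geometric counterpart of Steinberg's tensor product theorem, analogous to our Lemma \ref{lem:convolution}, was proved by P.~Achar and S.~Riche \cite{AR}. The idea of producing counterexamples from Euler classes in the local intersection forms of \cite{JMW} is due to G.~Williamson \cite{Williamson}.

The article is organized as follows. Section \ref{sec:prelim} contains preliminaries, and in Section \ref{sec:criterion} we derive the geometric consequence of the conjecture. In Section \ref{sec:sheaves}, we study a family of parity sheaves for the symplectic loop group, whose intersection numbers are computed in Section \ref{sec:numbers}. The counterexamples are constructed in Section \ref{sec:counter}.

\section{Preliminaries} \label{sec:prelim}

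We use the notation of \cite{Jantzen}. All modules are finite-dimensional, and we assume that $p>h$.

\subsection{Split homomorphisms}

We call a homomorphism $f$ of $G$-modules \emph{split} if $fgf=f$ for some homomorphism $g$. The image of a split homomorphism is a direct summand of its target. We say that $f$ \emph{factors through} $f'$ if $f=uf'v$ for some homomorphisms $u$ and $v$.

\begin{Lemma} \label{lem:split}
Let $f\colon M\to N$ and $f'$ be homomorphisms of $G$-modules.
\begin{enumerate}
\item If $f$ and $f'$ factor through each other and $f'$ is split then $f$ is split.
\item If $M$ and $N$ are tilting and $f\neq0$ then there is a tilting module $T$ such that the identity of some Steinberg module $\St_r$ factors through $\id_T\otimes f$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) The identity of $\im(f')$ factors through $f'$, so it can be written as $ufv$. Since $f$ and $f'$ have the same rank, we get $\im(fv)=\im(f)$ and hence $f(vu)f=f$.

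(2) After tensoring with $M^*$, we may assume that $0$ is a weight of $\im(f)$. Choose $r$ such that no non-zero weight of $M$ or $N$ is divisible by $p^r$. For a subquotient $E$ of $M$ or $N$, the component of $\St_r\otimes E$ in the $G_r$-block of $\St_r$ is a $G$-summand, and it is a sum of $\dim E_0$ copies of $\St_r$. This component is an exact functor of $E$. Thus $\id_{\St_r}\otimes f$ has a non-zero component between two summands isomorphic to $\St_r$.
\end{proof}

\subsection{Parity complexes} \label{subsec:parity}

Let $H$ be the complex Langlands dual group of $G$ and let $K=H(\C[[t]])$. We write $\pi\colon\Fl\to\Gr$ for the projection from the affine flag variety of $H$ to the affine Grassmannian. Parity complexes on partial affine flag varieties are taken with respect to the $K$-orbits. The coefficient ring $R$ is $\kk$, its ring of Witt vectors $\OO$, or $\Q$. Parity complexes lift to the equivariant derived category. They are preserved by convolution and by direct and inverse images along projections \cite[Section 4.1]{JMW}. In particular, they are preserved by convolution with the constant sheaf on a smooth Schubert variety.

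We identify $K$-equivariant perverse sheaves on $\Gr$ with $G$-modules \cite{MV}. Then the parity sheaves are the indecomposable tilting modules \cite{JMW2,MR}, and the same holds over $\OO$ because both kinds of objects lift uniquely. So a parity complex $\cF$ on $\Gr$ is isomorphic to $\bigoplus_dU^d(\cF)[-d]$, where
\[ U^d(\cF)={}^{\mathrm p}H^d(\cF) \]
is tilting. We set $U(\cF)=\bigoplus_dU^d(\cF)$. A morphism $\cF\to\cF[2j]$ induces homomorphisms $U^d(\cF)\to U^{d+2j}(\cF)$. These are zero for the multiplication by a class in $H^{2j}(\Gr)$ with $j>0$, as such a class preserves the summands $U^d(\cF)[-d]$.

For an orbit $j\colon O\to\cP$ in a partial affine flag variety and a parity complex $\cF$ on $\cP$, let $C_O^d(\cF)$ be a stalk of $\mathcal H^{d-\dim O}(j^!\cF)$. A self-duality of $\cF$ yields an \emph{intersection form}
\[ \langle-,-\rangle\colon C_O^d(\cF)\times C_O^{-d}(\cF)\longrightarrow R . \]
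Suppose that $\cF$ is the direct image of $R_Y[\dim Y]$ along an equivariant map from a smooth projective variety $Y$. Then $C_O^\bullet(\cF)$ is the homology of a fiber, and the form is the intersection product in the preimage of a transversal slice. If the form takes an invertible value in degree $d$ then the parity sheaf of $O$, shifted by $-d$, is a summand of $\cF$. For these facts, see \cite[Section 3]{JMW}.

For $O=\Gr^\nu$, there is a natural surjection
\begin{equation} \label{eq:costalk}
C_O^d(\cF)\longrightarrow\Hom_G\big(\Delta(\nu),U^d(\cF)\big),
\end{equation}
whose kernel is the contribution of the $U^e(\cF)$ with $e<d$. The map $j^!\to j^*$ on a perverse sheaf can be non-zero only in degree $-\dim O$. Hence the intersection form factors through \eqref{eq:costalk}, where it is given by composition with the dual homomorphism.

\section{A geometric consequence of the conjecture} \label{sec:criterion}

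In this section, we take $R=\kk$. The $K$-orbits on $\Fl$ are indexed by the elements $w$ of the extended affine Weyl group $W_{\mathrm{ext}}$ such that $w\cdot0$ is dominant. Let $\cE_w$ be the corresponding parity sheaf. We call $w$ \emph{restricted} if $w\cdot0\in X_1$. Every index can be written uniquely as $t_\nu w$ with $\nu$ dominant and $w$ restricted. For restricted $w$, the weight $w\cdot0+p\rho$ lies in $(p-1)\rho+X_1$, so the tilting module conjecture implies the following statement:
\begin{equation} \label{eq:D}
T(w\cdot0+p\rho)\text{ is indecomposable over }G_1\text{ for all restricted }w. \tag{D}
\end{equation}

\begin{Lemma} \label{lem:convolution}
If \eqref{eq:D} holds then $T(\nu)*\cE_w\cong\cE_{t_\nu w}$, up to a shift, for all dominant $\nu$ and all restricted $w$.
\end{Lemma}
\begin{proof}
The split Grothendieck group of parity complexes on $\Fl$, modulo shifts, is the spherical module $\Z\otimes_{\Z W}\Z W_{\mathrm{ext}}$. By \cite[Theorem 1.4 and Remark 1.5]{RW}, it has a homomorphism of right $\Z W_{\mathrm{ext}}$-modules to the antispherical module $\mathrm{sgn}\otimes_{\Z W}\Z W_{\mathrm{ext}}$ that sends $[\cE_y]$ to the $p$-canonical basis element of $t_\rho y$. By \cite{AMRW}, the map $1\otimes x\mapsto\chi(x\cdot0)$ sends this element to $\mathrm{ch}\,T(y\cdot0+p\rho)$.

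Convolution with a tilting module $M$ acts on the spherical module by the central element $\sum_\mu(\dim M_\mu)t_\mu$; see \cite{Lusztig,JMW2}. By Brauer's formula, this element acts on characters as multiplication by $\mathrm{ch}\,M^{(1)}$. So $[T(\nu)*\cE_w]$ is sent to the character of $T(w\cdot0+p\rho)\otimes T(\nu)^{(1)}$. By \eqref{eq:D} and \cite[II.E.9]{Jantzen}, this module is $T(t_\nu w\cdot0+p\rho)$. The claim follows because tilting characters are linearly independent.
\end{proof}

Let $N$ be the dimension of the fibers of $\pi$. Let $\omega$ be a homogeneous polynomial of degree $N$ in the first Chern classes of the $H(\C((t)))$-equivariant line bundles on $\Fl$.

\begin{Proposition} \label{prop:criterion}
If \eqref{eq:D} holds then $\omega$ acts on $U(\pi_*\cF)$ by a split endomorphism, for every parity complex $\cF$ on $\Fl$.
\end{Proposition}
\begin{proof}
For a tilting module $T$, we have $U(\pi_*(T*\cF))\cong T\otimes U(\pi_*\cF)$, and $\omega$ acts as $\id_T\otimes\omega$ by equivariance. By Lemma \ref{lem:convolution}, we may therefore assume that $\cF=\cE_w$ with $w$ restricted. If $w=e$ then $G$ acts trivially on $U(\pi_*\cF)$ and the claim is clear. We show that $\omega$ acts as zero if $w\neq e$.

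Suppose that it does not. By Lemma \ref{lem:split}, there are a tilting module $T$, an integer $d$ and morphisms
\[ u\colon\St_r[-d]\to\pi_*(T*\cE_w) \qquad\text{and}\qquad v\colon\pi_*(T*\cE_w)\to\St_r[-d-2N] \]
with $v\omega u=\id$. As $\pi^!=\pi^*[2N]$, adjunction gives morphisms
\[ \pi^*\St_r[-d]\longrightarrow T*\cE_w\longrightarrow\pi^*\St_r[-d]. \]
Their composite is non-zero, because $v\omega u$ factors through its direct image. It is a scalar, because $\pi$ is smooth with connected fibers. Hence a shift of $\pi^*\St_r\cong\St_r*\cE_e[-N]$ is a summand of $T*\cE_w$. This contradicts Lemma \ref{lem:convolution}.
\end{proof}

\section{Parity sheaves for the symplectic loop group} \label{sec:sheaves}

From now on, let $G=\Spin_{2n+1}$, so that $H$ is the adjoint group of $\Sp_{2n}(\C)$ and $h=2n$. In this section and the next one, $R$ is $\OO$ or $\Q$. We fix $0\leq a\leq n-2$ and set
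\[ b=n-a \qquad\text{and}\qquad D=n+a-1 . \]
We write $\IG(j,2k)$ for the variety of isotropic $j$-planes in a symplectic space of dimension $2k$. It has dimension $2jk-j(3j-1)/2$.

\subsection{Vertices of the building}

We describe partial affine flag varieties in terms of the building of $\Sp_{2n}(\C((t)))$. The vertices of the standard apartment are the points of $(\frac12\Z)^n$, and they are the fixed points of the maximal torus of $\Sp_{2n}(\C)$. The \emph{type} of such a vertex is the number of its non-integral coordinates. A vertex of type $j$ carries two symplectic spaces, of dimensions $2j$ and $2n-2j$. Its neighbors of type $j-k$ correspond to the isotropic $k$-planes in the first space, and its neighbors of type $j+k$ to those in the second space.

Let $\Lambda_0=(0^n)$. The vertices of type $n$ form the non-neutral component of $\Gr$, and their symplectic spaces form a bundle $\cV$ of rank $2n$. We denote by $\nu_j$ the weight $(\frac32^{\,j},\frac12^{\,n-j})$ and by $L_0$ the vertex $\nu_0$. The closed orbit $\Gr^{\nu_0}$ corresponds to the spin module $S$.

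Let $\cP$ be the ind-variety of vertices of type $1$. For $0\leq s\leq n-2$, let $O_s\subseteq\cP$ be the orbit of $(1^s,\frac12,0^{n-1-s})$. It has dimension $2n(s+1)-s^2-1$. We write $\cI_s$ for its parity sheaf, with a self-duality that is the standard one on $O_s$.

The adjacent pairs $(P,L)$ of types $1$ and $n$ have projections $q_1$ to $\cP$ and $q_2$ to $\Gr$. For a parity complex $\cG$ on $\cP$, we set
\[ \cR(\cG)=q_{2*}q_1^*\cG[n(n-1)/2] \qquad\text{and}\qquad C^d(\cG)=C^d_{\Gr^{\nu_0}}\big(\cR(\cG)\big). \]
The functor $\cR$ commutes with duality. A pair $(P,L)$ determines an isotropic $(n-1)$-plane $\cW\subseteq\cV$. Let $w_1,\ldots,w_{n-1}$ be the Chern roots of $\cW^*$ and let $\sigma=\sum_iw_i$. Symmetric functions in the $w_i$ act on the functor $\cR$.

Let $F\cong\IG(n-1,2n)$ be the variety of neighbors of $L_0$ in $\cP$, and let $M_0$ be the Lagrangian at $L_0$ that corresponds to $\Lambda_0$. The stratum $X_s=F\cap O_s$ is given by $\dim(\cW\cap M_0)=n-1-s$. It is an affine bundle over the variety of flags $\cW\cap M_0\subseteq\cW^\perp\cap M_0$ in $M_0$, and
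\[ \dim X_s=s(n-s)+s(s+1)/2+n-1 . \]
By base change, $C^\bullet(\cG)$ is the cohomology of the $!$-restriction of $\cG$ to $F$, up to a shift. By parity, it has a filtration with subquotients
\begin{equation} \label{eq:filtration}
H^\bullet(X_s)\otimes C^\bullet_{O_s}(\cG),\qquad\text{where }H^0(X_s)\otimes C^e_{O_s}(\cG)\text{ has degree }e-(n+s-1).
\end{equation}
Here we have used that $2\dim X_s-\dim O_s+n=n+s-1$.

\subsection{Two resolutions}

\begin{Lemma} \label{lem:bound}
For $s<a$, we have $C^e_{O_s}(\cI_a)=0$ if $e<4-(a-s)$.
\end{Lemma}
\begin{proof}
Consider the smooth projective variety of pairs $(Q,P)$, where $Q$ is a neighbor of $\Lambda_0$ of type $n-1$ and $P$ is a neighbor of $Q$ of type $1$. It resolves $\overline{O_{n-2}}=\bigcup_sO_s$. Let $\mathcal B$ be the direct image of its perverse constant sheaf.

The fiber over a point of $O_s$ consists of the isotropic $(n-1)$-planes at $\Lambda_0$ that contain a fixed $(s+1)$-plane. So it is $\IG(k,2k+2)$, with $k=n-2-s$. Let $I$ be its tautological bundle. We compute its normal bundle in $K$-theory, modulo trivial bundles. The normal bundle in the variety of all $Q$ is $-(s+1)I$, and the tangent bundle along the choice of $P$ is $\Sym^2I+(s+2)I$. Thus the normal bundle in the preimage of a slice has class $\Sym^2I+I$. It has rank $k(k+3)/2$, which is $k$ less than the dimension of the fiber. The localization formula gives
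\[ \int_{\IG(k,2k+2)}e(\Sym^2I^*\oplus I^*)\,c_1(I^*)^k=\pm2^kk!\sum_{j=1}^{k+1}\prod_{i\neq j}\frac{t_i^2}{t_i^2-t_j^2}=\pm2^kk!, \]
which is invertible in $R$. Hence $\cI_s[k]$ is a summand of $\mathcal B$, and so is $\cI_s[k-2]$ if $k\geq1$.

For $s<a$, these two summands exhaust the two lowest non-zero components of $C^\bullet_{O_s}(\mathcal B)$, which have rank one and degrees $-k$ and $-k+2$. The summand $\cI_a[n-2-a]$ therefore contributes only in degrees $\geq-k+4$, as claimed.
\end{proof}

Our second resolution is the variety $Y$ of triples $(Q,\Lambda,P)$, defined as follows. The vertex $Q$ is a neighbor of $\Lambda_0$ of type $a$, and $\Lambda$ is a neighbor of $Q$ of type $0$. (For $a=0$, both are equal to $\Lambda_0$.) If $I$ denotes the isotropic $a$-plane at $\Lambda$ corresponding to $Q$, then $P$ is a neighbor of $\Lambda$ corresponding to a line in $I^\perp$. The variety $Y$ is smooth and projective of dimension $\dim O_a$. It maps onto $\overline{O_a}$, isomorphically over $O_a$. We write $\cY$ for the direct image of $R_Y[\dim Y]$.

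For any neighbor $L$ of $P$ of type $n$, the vertex $\Lambda$ determines a Lagrangian $\cW^+\supseteq\cW$ at $L$. The line $\cW^+/\cW$ depends only on $(\Lambda,P)$, so we obtain a class
\[ \zeta=c_1\big((\cW^+/\cW)^*\big)\in H^2(Y). \]
Over $X_a$, we have $\cW^+=\cW+(\cW^\perp\cap M_0)$ and $\sigma=2c_1((\cW\cap M_0)^*)+\zeta$. Hence $\sigma$ and $\zeta$ form a basis of $H^2(X_a)$ if $a\geq1$. Now \eqref{eq:filtration} and Lemma \ref{lem:bound} give the following result.

\begin{Corollary} \label{cor:classes}
We have $C^d(\cI_a)=0$ for $d<-D$. Restriction to $X_a$ identifies $C^{-D}(\cI_a)$ with $H^0(X_a)$ and $C^{-D+2}(\cI_a)$ with $H^2(X_a)$.
\end{Corollary}

We write $\alpha$ and $\beta$ for the classes that restrict to $1$ and $\zeta$, respectively. Then $\sigma\alpha$ and $\beta$ span $C^{-D+2}(\cI_a)$.

\subsection{Reduction of the rank}

Suppose that $a\geq1$. A prime will denote the objects that are attached to $(n-1,a-1)$ instead of $(n,a)$. Consider the cocharacter of $\Sp_{2n}(\C)$ given by the first coordinate. Its fixed vertices consist of a first coordinate and a vertex for $\Sp_{2n-2}$. Let $\mathbf N$ be the unipotent radical of the associated parabolic subgroup.

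\begin{Lemma} \label{lem:Levi}
The points of $\overline{O_a}$ whose limit has first coordinate $1$ form an open subset $\Omega$. It is an affine bundle of rank $2n+1$ over $\overline{O'_{a-1}}$. Over $\Omega$, the variety $Y$ and the sheaf $\cI_a$ are the pullbacks of $Y'$ and $\cI'_{a-1}[2n+1]$.

Similarly, on the open subset of its support where the limit has first coordinate $\frac32$, the complex $\cR(\cI_a)$ is the pullback of $\cR'(\cI'_{a-1})[3n]$ along an affine bundle of rank $3n$. This is compatible with the action of symmetric functions.
\end{Lemma}
\begin{proof}
The set $\Omega$ is open because $1$ is the largest first coordinate that occurs. Its preimage in $Y$ is the attracting set of the fixed component where $Q$, $\Lambda$ and $P$ have first coordinates $\frac12$, $1$ and $1$. This component is $Y'$, so the attracting set is an affine bundle over $Y'$ of rank $\dim Y-\dim Y'=2n+1$.

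The group $\mathbf N(\C[[t]])$ preserves the fibers of this bundle. Counting roots shows that its orbits through the points of $\overline{O'_{a-1}}$ are affine spaces of dimension $2n+1$. Since orbits of unipotent groups on affine spaces are closed, each fiber is a single orbit and maps isomorphically to its image in $\Omega$. This proves the claims on $\Omega$ and $Y$. As $\Omega$ is a union of Iwahori orbits, the restriction of $\cI_a$ is indecomposable \cite[Proposition 2.11]{JMW}, and the claim on $\cI_a$ follows.

For the last statement, apply the same argument to the quadruples $(Q,\Lambda,P,L)$. The rank of the bundle is now $(2n+1)+(n-1)=3n$, which is also the dimension of the orbit of $L$. On the fixed component, $\cW$ is the sum of $\cW'$ and a trivial line bundle.
\end{proof}

Now suppose that $p=2n+1$ and $R=\OO$. The tilting module $T=V\otimes S$ has Weyl factors $\Delta(\nu_1)$ and $S$. Clifford multiplication $\kappa\colon T\to S$ and its dual $\iota\colon S\to T$ generate $\Hom_G(T,S)$ and $\Hom_G(S,T)$, and $\kappa\iota$ is equal to $\dim V=p$, up to a unit. Thus $T=T(\nu_1)$, and $\End_G(T)$ has the basis $\{\id,\iota\kappa\}$.

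\begin{Proposition} \label{prop:lowest}
Suppose that $p=2n+1$ and $a\geq1$, and write $U^d=U^d(\cR(\cI_a))$. Then
\[ U^d=0\text{ for }d<-D,\qquad U^{-D}\cong S,\qquad U^{-D+2}\cong T\oplus S^{\oplus r} \]
for some $r$, and $\Hom_G(S,U^{-D+2})$ is spanned by the images of $\sigma\alpha$ and $\beta$. For a symmetric function $f$ of degree $D-2$, the value of the form $\langle-,f-\rangle$ on a generator of $\Hom_G(\Delta(\nu_1),U^{-D+2})$ is $\langle\alpha',f\alpha'\rangle$, up to a unit that does not depend on $f$.
\end{Proposition}
\begin{proof}
The support of $\cR(\cI_a)$ is the union of the $\Gr^{\nu_j}$ with $j\leq a$. Applying Lemma \ref{lem:Levi} $j$ times identifies $C^\bullet_{\Gr^{\nu_j}}(\cR(\cI_a))$, together with its intersection form, with the module $C^\bullet(\cI_{a-j})$ in rank $n-j$. By Corollary \ref{cor:classes}, its lowest component has rank one and degree $-D+2j$. All claims now follow from \eqref{eq:costalk}.
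\end{proof}

\section{Intersection numbers} \label{sec:numbers}

\subsection{Functionals on symmetric functions}

We write $e_j$ and $h_j$ for the elementary and the complete symmetric functions in the $w_i$, and $[r^j]$ for the coefficient of $r^j$. Define a $\Z$-valued linear functional $\gamma$ on symmetric functions by
\[ \gamma\Big(\prod_ig(w_i)\Big)=\frac{2}{g(1)+g(-1)}, \]
where $g(w)=1+g_1w+g_2w^2+\cdots$ has indeterminate coefficients. It vanishes in odd degrees. For $f$ homogeneous of degree $d$, we set
\[ \Gamma_f(r)=\sum_j\gamma(fe_j)\,r^j \qquad\text{and}\qquad J_c(f)=(-1)^{d+c}\,[r^{d-2c}]\,\frac{\Gamma_f(r)}{(1-r^2)^{c+1}} . \]
For $m,c\geq1$ and $l\geq0$, we further set
\begin{align*}
f_{m,l}&=h_{m+1}e_l+2\sum_{j=1}^l(-1)^jh_{m+1+j}\,e_{l-j},\\
N_c(m,l)&=\binom{m-1}{c-1}\binom{l+1}{c}-\binom{m}{c-1}\binom{l}{c}.
\end{align*}

\begin{Lemma} \label{lem:J}
We have $J_c(f_{m,l})=N_c(m,l)$, and for $f$ homogeneous of degree $d$, we have
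\begin{equation} \label{eq:Pieri}
J_c(\sigma f)=(d+2-2c)\,J_{c-1}(f)+(2c+1)\,J_c(f).
\end{equation}
\end{Lemma}
\begin{proof}
For $f=\prod_ig(w_i)$, we have $\Gamma_f=2/\big((1+r)g(1)+(1-r)g(-1)\big)$. Replacing $g(w)$ by $(1+\epsilon w)g(w)$ and differentiating at $\epsilon=0$ gives $\Gamma_{\sigma f}=(1-r^2)\Gamma_f'-r\Gamma_f$. Therefore
\[ \frac{\Gamma_{\sigma f}}{(1-r^2)^{c+1}}=\Big(\frac{\Gamma_f}{(1-r^2)^c}\Big)'-(2c+1)\frac{r\,\Gamma_f}{(1-r^2)^{c+1}}, \]
and \eqref{eq:Pieri} follows.

Next, $f_{m,l}$ is the coefficient of $u^{m+1}v^l$ in $\frac{u-v}{u+v}\prod_i\frac{1+vw_i}{1-uw_i}$, expanded in powers of $v$. Applying $\Gamma$ to this series gives
\[ \frac{(u-v)(1-u^2)}{(u+v)(1+uv+ru+rv)}=\frac{u-v}{u+v}+(u-v)\sum_{k\geq0}(-M)^{k+1}v^k,\qquad M=\frac{r+u}{1+ru}. \]
The first term on the right has total degree zero and does not contribute. From $M=r+u(1-r^2)/(1+ru)$, we get
\[ [u^m]M^k=\sum_{j\geq1}(-1)^{m-j}\binom kj\binom{m-1}{j-1}r^{m+k-2j}(1-r^2)^j . \]
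Since $[r^{2(j-c)}](1-r^2)^{j-c-1}=\delta_{j,c}$, it follows that
\[ [u^mr^{m+k-2c}]\,\frac{M^k}{(1-r^2)^{c+1}}=(-1)^{m-c}\binom kc\binom{m-1}{c-1}. \]
Substituting this in $\Gamma_{f_{m,l}}=(-1)^{l+1}\big([u^m]M^{l+1}+[u^{m+1}]M^l\big)$ proves the first claim.
\end{proof}

In particular, we have
\begin{equation} \label{eq:test}
J_c(f_{m,c-1})=\binom{m-1}{c-1} \qquad\text{and}\qquad J_{c+1}(f_{m,c-1})=0 .
\end{equation}

\subsection{A self-intersection}

Let $Z\subseteq Y$ be the locus where $Q$ and $P$ are adjacent to $L_0$. It is an iterated bundle, whose fibers are the Grassmannian of $a$-planes in $\C^n$ (for $Q$), the variety $\IG(a,2a)$ (for $\Lambda$) and $\PP^{n-1}$ (for $P$). It maps birationally onto $\overline{X_a}$. So its fundamental class is an element $z\in C^{-D}(\cY)$, and $z$ and $\zeta z$ restrict to $1$ and $\zeta$ on $X_a$.

\begin{Lemma} \label{lem:selfint}
Let $e\in\{0,1,2\}$ and let $f$ be a symmetric function of degree $D-e$. Up to a sign that depends only on $n$ and $a$, we have
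\[ 2^{-a}\langle z,\zeta^efz\rangle=\begin{cases}J_a(f)&\text{if }e=0,\\ \frac12J_{a-1}(f)-J_a(f)&\text{if }e=1,\\ J_a(f)-J_{a-1}(f)&\text{if }e=2.\end{cases} \]
\end{Lemma}
\begin{proof}
We apply the localization formula to the Euler class of the normal bundle of $Z$, with equivariant parameters $t_1,\ldots,t_n$. A fixed point consists of an $a$-subset $A\subseteq\{1,\ldots,n\}$, of weights $w_i=\pm t_i$ with $w_k=t_k$ for $k\notin A$, and of an index $j$. At this point, $\zeta=w_j$ and $f$ is evaluated at the $w_i$ with $i\neq j$.

Write $\Pi_A(w)$ for the product of the $w_i+w_k$ over $i\leq k$ in $A$, and $\Pi(w)$ for the product over all $i\leq k$. Up to constant signs, the tangent weights of the variety of quadruples $(Q,\Lambda,P,L)$ have the product
\[ \prod_{i\in A,\,k\notin A}(t_i^2-t_k^2)\cdot\Pi_A(t)\,\Pi_A(w)\,\Pi(w)\cdot\frac{\prod_{i\neq j}(w_j-w_i)}{\prod_{i\in A}(w_i+w_j)} . \]
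Those of $\Gr^{\nu_0}$ have the product $\Pi(t)$, and those of $Z$ have the product
\[ \prod_{i\in A,\,k\notin A}(t_i-t_k)\cdot\Pi_A(w)\cdot\prod_{i\neq j}(w_j-w_i). \]
Dividing the first product by the second one and by the square of the third one, we obtain
\[ \pm\langle z,\zeta^efz\rangle=\sum_{A,w,j}\frac{\zeta^ef}{\prod_{i\neq j}(\zeta-w_i)}\prod_{i\in A}\Big(\frac1{w_i+\zeta}\prod_{k\notin A}\frac{w_i+t_k}{t_i-t_k}\Big). \]
This is independent of $t$, so we may average over all sign changes of the $t_i$. The result is
\begin{equation} \label{eq:average}
\pm2^{-n}\sum_{w,j}\frac{\zeta^ef\cdot\Phi(\zeta)}{\prod_{i\neq j}(\zeta-w_i)},\qquad \Phi(\xi)=\sum_{|A|=a}\prod_{i\in A}\frac1{w_i+\xi}\Big(1+\prod_{k\notin A}\frac{w_k+w_i}{w_k-w_i}\Big),
\end{equation}
where $w$ now runs over all $2^n$ choices of signs.

The function $\Phi(\xi)\prod_i(w_i+\xi)$ is symmetric in the $w_i$ and has at most simple poles along the diagonals. So it is a polynomial. It is homogeneous of degree $b$, and it has degree at most one in each $w_i$ because $\Phi$ is bounded as $w_i\to\infty$. Hence it equals $\sum_kc_k\,\xi^ke_{b-k}(w_1,\ldots,w_n)$ for some constants $c_k$. Letting $b-k$ of the variables tend to infinity, we see that $c_k$ is the limit of $\xi^a\Phi(\xi)$ for $\xi\to\infty$, formed in $a+k$ variables. Evaluate this constant for $w_1\gg w_2\gg\cdots$. A subset $A$ contributes $2^a$ if each of its elements is followed by an even number of non-elements, and $0$ otherwise. Thus $c_k=2^a\binom{a+\lfloor k/2\rfloor}{a}$, which gives
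\[ \Phi(\zeta)=\frac{2^a}{2\zeta\prod_{i\neq j}(w_i+\zeta)}\cdot[r^b]\,\frac{(1+r\zeta)^2\prod_{i\neq j}(1+rw_i)}{(1-r^2\zeta^2)^{a+1}} . \]

Now let $g_+$ be the even part of $g$. For $k\geq0$, the expression
\[ 2^{-n}\sum_{w,j}\frac{\zeta^k\prod_{i\neq j}g(w_i)}{\zeta\prod_{i\neq j}(\zeta^2-w_i^2)} \]
vanishes if $k$ is even. If $k$ is odd, it equals
\[ \prod_ig_+(t_i)\cdot\sum_j\frac{t_j^{k-1}}{g_+(t_j)\prod_{i\neq j}(t_j^2-t_i^2)} . \]
In both cases, its value at $t=0$ is $[\xi^{2n-1-k}]\,g_+(\xi)^{-1}$. This is the value of $\gamma$ on the component of degree $2n-1-k$ of $\prod_ig(w_i)$. Hence \eqref{eq:average} equals
\[ \pm2^{a-1}\,[r^b]\,\frac{(1+r)^2\,\Gamma_f(r)}{(1-r^2)^{a+1}} . \]
The series $\Gamma_f$ has the parity of $\deg f=b+2a-1-e$. So we may replace $(1+r)^2$ by $2r$ if $e$ is even and by $1+r^2$ if $e$ is odd. The three formulas follow, using $1+r^2=(1-r^2)+2r^2$ for $e=1$ and $2r=2r(1-r^2)+2r^3$ for $e=2$.
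\end{proof}

From now on, we divide the intersection forms on $C^\bullet(\cY)$ and $C^\bullet(\cI_a)$ by the constant $\pm2^a$ of the lemma.

\subsection{The intersection form of the parity sheaf}

\begin{Lemma} \label{lem:theta}
Let $f$ be a symmetric function, of degree $D$, $D-1$ and $D-2$, respectively, in the three formulas below. Then $\langle\alpha,f\alpha\rangle=J_a(f)$. If $a\geq3$ then there is a number $\vartheta(n,a)\in\Q$ such that
\[ \langle\beta,f\alpha\rangle=\tfrac12J_{a-1}(f)-J_a(f) \qquad\text{and}\qquad \langle\beta,f\beta\rangle=J_a(f)-J_{a-1}(f)-\vartheta(n,a)J_{a-2}(f). \]
Furthermore, we have $\vartheta(n,a)=\pm\vartheta(n-1,a-1)$ for $a\geq4$.
\end{Lemma}
\begin{proof}
After extension of scalars to the fraction field of $\OO$, the sheaf $\cI_a$ for $R=\Q$ becomes a summand of the one for $R=\OO$. By Corollary \ref{cor:classes}, the complement does not contribute to $C^d$ for $d\leq-D+2$. So we may assume that $R=\Q$.

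Decompose $\cY$ as the sum of $\cI_a$ and of complexes $\cI_s[j]$ with $s<a$. Using this decomposition for $u'$ and the dual one for $u$, we can write $\langle u,fu'\rangle$ as a sum of pairings in the modules $C^\bullet(\cI_s)$. Each term pairs the images of $u$ and $u'$ under morphisms $\cY\to\cI_s[-j]$ and $\cY\to\cI_s[j]$. By Corollary \ref{cor:classes}, the components of $z$ and $\zeta z$ in $\cI_a$ are $\alpha$ and $\beta$.

Take $u=\zeta^ez$ and $u'=\zeta^{e'}z$ with $e,e'\in\{0,1\}$. The module $C^\bullet(\cI_s)$ lies in the degrees $-D+(a-s)+2\Z_{\geq0}$. So a summand $\cI_s[j]$ can contribute only if $a-s\leq e+e'$. This proves the first formula.

A contribution with $s=a-1$ involves the image of $\zeta z$ in $C^{-D+1}(\cI_{a-1})$ under a morphism $g\colon\cY\to\cI_{a-1}[-1]$. We claim that this image is zero. It is an element of $H^0(X_{a-1})$, so we may restrict to a small ball around a point $P\in X_{a-1}$. The codimension of $O_{a-1}$ in $\overline{O_a}$ is $2b+1$. On the ball, $g$ is therefore given by a homology class of complex dimension $b+1$ in the fiber of $Y$ over $P$, and $g\circ\zeta$ is its cap product with $\zeta$. In this fiber, $\Lambda$ runs through a projective line. For one $\Lambda$, the choices of $Q$ form a $\PP^{2b}$, and for the others $Q$ is unique. As $b+1\geq2$, our homology class lies on $\PP^{2b}$, where $\zeta$ vanishes. This proves the claim and the second formula.

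A contribution with $s=a-2$ requires $e=e'=1$ and $j=0$. Both images are then multiples of the generator of $H^0(X_{a-2})$. By the first formula for $a-2$, the third formula holds, where $\pm4\vartheta(n,a)$ is the sum over these summands of the products of the two coefficients.

Finally, these coefficients can be computed over $\Omega$, which meets $X_{a-2}$. There, $Y$ and $\zeta$ are pulled back from rank $n-1$ by Lemma \ref{lem:Levi}, so our decomposition descends to a decomposition of $\cY'$. The parts of $F$ and $Z$ over $\Omega$ are the attracting sets of $F'$ and $Z'$. Both are affine bundles of rank $n+1$, so $z$ is the pullback of $z'$. The coefficients for $(n,a)$ and $(n-1,a-1)$ are therefore equal, which proves the last claim.
\end{proof}

We will determine $\vartheta(n,a)$ by a congruence that holds at infinitely many primes. Consider the class
\[ \eta=\sigma\alpha+(2a+1)\beta . \]

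\begin{Proposition} \label{prop:numbers}
Suppose that $p=2n+1$ and $a\geq3$. There is an isomorphism $U^{-D+2}\cong T\oplus S$ under which $\eta$ and $\sigma\alpha$ correspond to $(\iota,0)$ and $(0,\id)$. For $f$ of degree $D-1$, we have
\begin{equation} \label{eq:first}
\langle\eta,f\alpha\rangle=\frac p2\,J_{a-1}(f),\qquad \langle\sigma\alpha,f\alpha\rangle=b\,J_{a-1}(f)+(2a+1)J_a(f),
\end{equation}
and for $f$ of degree $D-2$, we have
\begin{equation} \label{eq:second}
\langle\eta,f\eta\rangle=-p\,J_{a-1}(f)+\frac{p^2}4\cdot\frac{b+1}b\,J_{a-2}(f).
\end{equation}
\end{Proposition}
\begin{proof}
The formulas \eqref{eq:first} follow from Lemma \ref{lem:theta} and \eqref{eq:Pieri}, as $p=2a+2b+1$.

For $f=f_{n-1,a-2}$, the functional $\langle-,f\alpha\rangle$ on $\Hom_G(S,U^{-D+2})$ takes an invertible value on $\sigma\alpha$, by \eqref{eq:test}. Its values on $\eta$ and on $\iota$ are divisible by $p$, the latter because $\kappa\iota$ is. By Proposition \ref{prop:lowest}, this $\Hom$-space has rank $r+1$ and is spanned by $\eta$ and $\sigma\alpha$. So $r=1$, the image of $\sigma\alpha$ is a complement to $T$, and $\eta=\lambda\iota+p\mu\,\sigma\alpha$ with $\lambda\in\OO^\times$ and $\mu\in\OO$. We obtain the required isomorphism by multiplying the embedding of $T$ by $\lambda$ and adding to it a multiple of $\sigma\alpha\circ\kappa$.

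Now let $f$ have degree $D-2$ and write $J_c=J_c(f)$. Lemma \ref{lem:theta} and \eqref{eq:Pieri} give
\begin{align}
\langle\eta,f\sigma\alpha\rangle&=\frac p2\big((b+1)J_{a-2}+(2a-1)J_{a-1}\big), \label{eq:etasigma}\\
\langle\eta,f\beta\rangle&=-\frac p2J_{a-1}+\Big(\frac{b+1}2-(2a+1)\vartheta(n,a)\Big)J_{a-2}. \label{eq:etabeta}
\end{align}
The left side of \eqref{eq:etabeta} is divisible by $p$ because $\eta=\iota$. For $f=f_{n-1,a-3}$, the number $J_{a-2}$ is invertible by \eqref{eq:test}. Since $2a+1\equiv-2b$, we conclude that
\begin{equation} \label{eq:congruence}
\vartheta(n,a)\equiv-\frac{b+1}{4b}\pmod p .
\end{equation}
For every prime $\tilde p=2\tilde n+1\geq p$, the same argument applies to $(\tilde n,\tilde n-b)$, and $\vartheta(\tilde n,\tilde n-b)=\pm\vartheta(n,a)$ by Lemma \ref{lem:theta}. So the rational numbers $\vartheta(n,a)^2$ and $((b+1)/4b)^2$ are congruent modulo infinitely many primes, and hence equal. As $p\nmid b+1$, the congruence \eqref{eq:congruence} fixes the sign, and $\vartheta(n,a)=-(b+1)/4b$. The coefficient of $J_{a-2}$ in \eqref{eq:etabeta} is thus $p(b+1)/4b$. Adding \eqref{eq:etasigma} and $2a+1$ times \eqref{eq:etabeta} gives \eqref{eq:second}.
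\end{proof}

\section{The counterexamples} \label{sec:counter}

Throughout this section, $p=2n+1$ is a prime and $2\leq i\leq l<m$ are integers with
\begin{equation} \label{eq:hyp}
n=m+l-i+3 \qquad\text{and}\qquad im\equiv(i-1)(l+1)\pmod p .
\end{equation}
We take $a=i+1$, so that $b=m+l+2-2i\geq3$ and $D=m+l+3$.

\subsection{A Schubert class}

Let $\Fl_{1,2}$ be the ind-variety of triples $(L,\cL_1,\cL_2)$, where $L$ is a vertex of type $n$ and $\cL_1\subseteq\cL_2\subseteq\cV$ is an isotropic flag of dimensions $1$ and $2$. Write $\varpi\colon\Fl_{1,2}\to\Gr$ for the projection, and set $x=c_1(\cL_1^*)$ and $y=c_1((\cL_2/\cL_1)^*)$. We consider the class
\[ \varphi=\sum_{j=0}^{n+l-1}(-1)^jx^{n+m-1+j}\,y^{n+l-1-j} . \]

\begin{Lemma} \label{lem:phi}
If \eqref{eq:D} holds then $\varphi$ acts on $U(\varpi_*\cG)$ by a split endomorphism, for every parity complex $\cG$ on $\Fl_{1,2}$ with coefficients in $\kk$.
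\end{Lemma}
\begin{proof}
A point of $\Fl$ over $L$ is a complete isotropic flag $F_\bullet$ in $\cV$. Let $k\colon\Sigma\to\Fl_{1,2}\times_{\Gr}\Fl$ be the inclusion of the locus
\[ \cL_1\subseteq F_{n+1-m},\qquad \cL_2\subseteq F_{n-l} . \]
Its fibers over $\Fl_{1,2}$ are smooth Schubert varieties, since $n+1-m\leq n-l$. Pulling $\cG$ back to $\Sigma$ and pushing it forward to $\Fl$ therefore gives a parity complex $\cF$.

Write $U=U(\varpi_*\cG)$. Let $B$ be the cohomology ring of the flag variety of $H$, and choose $\omega$ to represent the class of a point in $B$. By the Leray--Hirsch theorem, restriction to $\Sigma$ is a split surjection $k^*\colon U\otimes B\to U(\pi_*\cF)$. Dually, the Gysin map $k_*$ is a split injection. Both commute with $\omega$, which acts on $U\otimes B$ through $B$ because classes from $\Gr$ act as zero. Hence $\omega$ on $U(\pi_*\cF)$ and $k_*\omega k^*=[\Sigma]\,\omega$ on $U\otimes B$ factor through each other.

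As $\omega$ annihilates the elements of positive degree in $B$, we have $[\Sigma]\,\omega=\varphi_0\otimes\omega$, where $\varphi_0(x,y)$ is the class of a fiber of $\Sigma\to\Fl$. The isotropic flags form a divisor of class $x+y$ in the variety of all flags $\cL_1\subseteq\cL_2\subseteq\C^{2n}$. Restriction to this divisor is surjective on cohomology, so its Gysin map is injective. In the ambient variety, our fiber has the class $x^{n+m-1}y^{n+l}$. This equals $(x+y)\varphi$, because $x^{2n}=0$. So we can take $\varphi_0=\varphi$, and the claim follows from Proposition \ref{prop:criterion} and Lemma \ref{lem:split}.
\end{proof}

\subsection{A determinant}

\begin{Lemma} \label{lem:det}
We have $N_i(m,l)\equiv0\pmod p$, and the following matrix is invertible modulo $p$:
\[ \mathbf M=\begin{pmatrix}
\frac{b+1}bN_{i-1}(m,l)&0&N_i(m+1,l)&N_i(m,l+1)\\
0&N_{i+1}(m,l)&N_{i+1}(m+1,l)&N_{i+1}(m,l+1)\\
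N_i(m+1,l)&N_{i+1}(m+1,l)&N_{i+1}(m+2,l)&N_{i+1}(m+1,l+1)\\
N_i(m,l+1)&N_{i+1}(m,l+1)&N_{i+1}(m+1,l+1)&N_{i+1}(m,l+2)
\end{pmatrix}. \]
\end{Lemma}
\begin{proof}
We compute in $\mathbb F_p$. Observe that
\[ N_c(m,l)=[u^{c-1}v^c]\,(v-u)(1+u)^{m-1}(1+v)^l . \]
Define a functional $\ell$ on Laurent polynomials by $\ell(u^jv^k)=\mu_j\mu'_k$, where
\[ \mu_j=\binom{m-1}{i-1-j}\Big/\binom{m-1}{i-1} \qquad\text{and}\qquad \mu'_j=\binom l{i-j}\Big/\binom li . \]
Up to a non-zero scalar, $\mathbf M$ is the Gram matrix of the form $(g,g')\mapsto\ell\big(gg'(v-u)/uv\big)$ on $uv$, $1$, $1+u$, $1+v$, with the first diagonal entry multiplied by $(b+1)/b$.

By \eqref{eq:hyp}, the numbers $\mu_1=\frac{i-1}{m-i+1}$ and $\mu_1'=\frac i{l-i+1}$ have a common value $\tau$. So $\ell(v-u)=0$, which is the first claim. We also get $b\tau=2i-1$. The elements
\[ \theta=1+\tau=\frac m{m-i+1},\qquad i-1+\tau=\tau(m-i+2),\qquad i+\tau=\tau(l-i+2) \]
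are non-zero, and we set
\[ A=\frac\theta i,\qquad A'=\frac\theta{i+1},\qquad B=\frac\theta{i-1+\tau},\qquad B'=\frac\theta{i+\tau}. \]
Then $\tau\mu_{-1}=1-A$ and $\mu_2/\tau^2=1-B$, and likewise with primes. Pass to the basis $uv,1,u,v$ and rescale $u$ and $v$ by $\tau$. Up to a scalar, the matrix becomes
\[ \begin{pmatrix}
\frac{b+1}b\cdot\frac{BB'}\theta&0&B&-B'\\
0&-\frac{AA'}\theta&A'&-A\\
B&A'&A'+B-A'B&0\\
-B'&-A&0&-A-B'+AB'
\end{pmatrix}. \]
Here we have used that $1/A'-1/A=1/B'-1/B=1/\theta$. By the same relations, the Schur complement of the upper left $2\times2$ block is
\[ \begin{pmatrix}-A'B&0\\0&AB'\end{pmatrix}+\frac\theta{b+1}\begin{pmatrix}B/B'&-1\\-1&B'/B\end{pmatrix}. \]
Its determinant is
\[ AA'BB'\Big(\frac{2i+\tau}{(b+1)\theta}-1\Big)=-AA'BB'\,\frac b{(b+1)\theta}, \]
because $(b+1)\theta=b+2i+\tau$. So the $4\times4$ matrix has determinant $(AA'BB')^2/\theta^3\neq0$.
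\end{proof}

\subsection{The main result}

\begin{Theorem} \label{thm:main}
Under the hypothesis \eqref{eq:hyp}, the statement \eqref{eq:D} is false for $\Spin_{2n+1}$ in characteristic $p=2n+1$. In particular, the tilting module conjecture fails.
\end{Theorem}
\begin{proof}
We first work over $\OO$. Consider the quadruples $(P,L,\cL_1,\cL_2)$, where $P$ and $L$ are adjacent, $\cL_1\subseteq\cW$ and $\cL_1\subseteq\cL_2\subseteq\cW^\perp$. They form a tower of projective bundles over the pairs $(P,L)$, with fibers $\PP^{n-2}$ and $\PP^{n-1}$, and $\cL_2$ is automatically isotropic. Pull $\cI_a$ back to this tower and push it forward to $\Fl_{1,2}$. With the self-dual shift, this gives a parity complex $\cG$, since each step is a convolution with the constant sheaf on a smooth Schubert variety.

Let $E$ be the second lowest non-zero component of $U(\varpi_*\cG)$. By the projective bundle formula and Propositions \ref{prop:lowest} and \ref{prop:numbers}, we have $E\cong T\oplus S^{\oplus3}$. Here $\eta$ corresponds to $\iota$, and $\sigma\alpha$, $x\alpha$ and $y\alpha$ correspond to the three copies of $S$. The polynomial $\varphi$ has degree $D+(2n-3)-2$, so it maps $E$ to the second highest component, which is dual to $E$. Choose self-dualities of $T$ and $S$ and let $\kappa$ be the dual of $\iota$, so that $\kappa\iota=\varepsilon p$ with $\varepsilon\in\OO^\times$. Then this map has the form
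\begin{equation} \label{eq:phi}
\begin{pmatrix}c+d\,\iota\kappa&\mathbf b^{\mathrm t}\,\iota\\ \mathbf b\,\kappa&\mathbf B\end{pmatrix}\colon T\oplus S^{\oplus3}\longrightarrow T\oplus S^{\oplus3},
\end{equation}
with $c,d\in\OO$, a vector $\mathbf b$ and a matrix $\mathbf B$. The pairings $\langle u,\varphi u'\rangle$ for $u,u'\in\{\eta,\sigma\alpha,x\alpha,y\alpha\}$ are the entries of $\varepsilon p(c+\varepsilon pd)$, $\varepsilon p\,\mathbf b$ and $\mathbf B$.

To compute them, we integrate along the tower. Modulo classes from $\Gr$, the Segre classes of $\cW$ and $\cW^\perp$ are the $h_j$ and the $e_j$, respectively. So $x^{n-2+j}y^{n-1+k}$ integrates to $h_je_k-h_{j+1}e_{k-1}$. It follows that
\begin{equation} \label{eq:push}
\varphi\,x^jy^k\quad\text{integrates to}\quad f_{m+j,\,l+k}\qquad\text{for }j+k\leq2 .
\end{equation}

Any symmetric function $f$ of degree $D-2$ induces an endomorphism $c_f+d_f\iota\kappa$ of $T$ in the same way, and $(c,d)=(c_f,d_f)$ for $f=f_{m,l}$. By Proposition \ref{prop:lowest} and Lemma \ref{lem:theta}, we have $\varepsilon c_f=\delta J_{a-1}(f)$ for a unit $\delta$ that does not depend on $f$. So \eqref{eq:second} gives
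\begin{equation} \label{eq:cd}
(\delta+1)J_{a-1}(f)=p\Big(\frac{b+1}{4b}J_{a-2}(f)-\varepsilon^2d_f\Big).
\end{equation}
Taking $f=f_{n-2,a-2}$ and using \eqref{eq:test}, we find that $\delta\equiv-1\pmod p$. Now take $f=f_{m,l}$. Then $J_{a-1}(f)=N_i(m,l)$ is divisible by $p$, by Lemmas \ref{lem:J} and \ref{lem:det}. So the left side of \eqref{eq:cd} is divisible by $p^2$, and
\[ c\equiv0,\qquad 4\varepsilon^2d\equiv\frac{b+1}bN_{i-1}(m,l)\pmod p . \]

Consider the symmetric matrix $\mathbf M_0=\left(\begin{smallmatrix}d&\mathbf b^{\mathrm t}\\ \mathbf b&\mathbf B\end{smallmatrix}\right)$ modulo $p$, and multiply its first row and column by $2\varepsilon$. Write $N_j=N_j(m,l)$. By \eqref{eq:Pieri}, \eqref{eq:first} and \eqref{eq:etasigma}, the upper left $2\times2$ block becomes
\[ \begin{pmatrix}\frac{b+1}bN_{i-1}&(b+1)N_{i-1}\\(b+1)N_{i-1}&b(b+1)N_{i-1}+(2a+1)^2N_{i+1}\end{pmatrix}. \]
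By \eqref{eq:first} and \eqref{eq:push}, the first two entries of the third column become
\[ N_i(m+1,l) \qquad\text{and}\qquad b\,N_i(m+1,l)+(2a+1)N_{i+1}(m+1,l), \]
and likewise for the fourth column, with $(m,l+1)$. The lower right block is that of $\mathbf M$, by Lemma \ref{lem:theta}. Subtract $b$ times the first row from the second one, divide the second row by $2a+1$, and do the same with the columns. The result is $\mathbf M$. Hence $\mathbf M_0$ is invertible modulo $p$, by Lemma \ref{lem:det}.

Since $c\equiv0$, the reduction of \eqref{eq:phi} modulo $p$ is the composite
\[ T\oplus S^{\oplus3}\xrightarrow{\ \kappa\oplus\id\ }S^{\oplus4}\xrightarrow{\ \mathbf M_0\ }S^{\oplus4}\xrightarrow{\ \iota\oplus\id\ }T\oplus S^{\oplus3}. \]
Its image is $\iota(S)\oplus S^{\oplus3}$. This is not a direct summand, because every homomorphism $T\to S$ over $\kk$ annihilates $\iota(S)$. So $\varphi$ is not split for the parity complex $\kk\otimes_\OO\cG$, and \eqref{eq:D} is false by Lemma \ref{lem:phi}.
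\end{proof}

\begin{Corollary}
The tilting module conjecture fails for $\Spin_p$ in characteristic $p$ when $p=29$, when $p\geq37$ and $p\equiv7\pmod{10}$, and when $p$ is sufficiently large.
\end{Corollary}
\begin{proof}
For $p=29$, take $(i,l,m)=(4,4,11)$. For $p=10l+7$ with $l\geq3$, take $i=3$ and $m=4l+3$. In both cases, $im-(i-1)(l+1)=p$.

In general, put $m=n+i-l-3$ and $q=2i-1$. For $q\not\equiv0$, the congruence in \eqref{eq:hyp} is equivalent to
\[ 4l\equiv q-7-4q^{-1}\pmod p . \]
The non-trivial exponential sums over its solutions $(i,l)$ are Kloosterman sums, up to a factor of modulus one. They are bounded by $2\sqrt p$ by \cite{Weil}. By Weyl's criterion, the points $(i/p,l/p)$ become equidistributed in the unit square as $p\to\infty$. So for large $p$, there is a solution with $2\leq i\leq p/10\leq l\leq p/5$, and then $l<m$.
\end{proof}

\begin{Remark}
For $p=37$ and $(i,l,m)=(3,3,15)$, the matrix of Lemma \ref{lem:det} is
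\[ \mathbf M\equiv\begin{pmatrix}18&0&4&9\\0&31&11&33\\4&11&5&13\\9&33&13&3\end{pmatrix},\qquad\text{with}\quad\det\mathbf M\equiv21\pmod{37}. \]
\end{Remark}

\begin{Remark}
Donkin's conjecture on good $(p,r)$-filtrations implies the tilting module conjecture \cite{Sobaje}, so it also fails for the groups in Theorem \ref{thm:main}. By \cite[Section 4.3]{BNPS4}, each of these groups has a projective indecomposable $G_1$-module that does not lift to $G$, or an induced module without a good $p$-filtration. We have not determined which alternative occurs. Our argument uses $p=h+1$, and it leaves the range $h+1<p<2h-4$ open.
\end{Remark}

\end{document}
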